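\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\aE}{\mathbf E}
\newcommand{\aP}{\mathbf P}
\newcommand{\LL}{\mathcal L_T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\err}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The zeta function and chaos on all mesoscopic scales]{The Riemann zeta function and multiplicative chaos:\\ the critical measure and the full mesoscopic range}
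\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $\tau$ is uniform on $[0,T]$ and $\delta_T\to0$, then $x\mapsto\zeta(1/2+i\tau+i\delta_Tx)$ converges, modulo scalar factors, to complex Gaussian multiplicative chaos if and only if $\delta_T\log T\to\infty$. Saksman and Webb obtained this convergence when $\delta_T$ tends to zero at an unspecified slow rate.

In the same range, and also for $\delta_T=1$, we show that the normalized squared modulus converges to a critical multiplicative chaos measure, jointly with the function itself. The results are unconditional and hold equally for Dirichlet $L$-functions to a large prime modulus. They contain the critical case of the Saksman--Webb conjectures on the global scale and on every mesoscopic scale, as well as the analogue for characters conjectured by Atherfold.
\end{abstract}

\maketitle
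\tableofcontents

\section{Introduction}

This article concerns the law of the Riemann zeta function in a window around a random point of height about $T$ on the critical line. We first describe the results informally and compare them with earlier work. Precise statements follow in Sections \ref{ss:global} and \ref{ss:meso}.

Saksman and Webb \cite[Theorem 1.1]{SW} proved that in a window of fixed length, zeta converges as a generalized function to a random Euler product, and they expressed the limit through complex Gaussian multiplicative chaos. By a diagonal argument they also obtained a purely Gaussian chaos in windows whose length $\delta_T$ tends to zero sufficiently slowly \cite[Theorems 1.2 and 1.5]{SW}. They asked how fast $\delta_T$ may decay. Convergence of generalized functions gives no limit for the modulus, and they conjectured that $|\zeta|^2$ gives rise to critical chaos, both globally and mesoscopically \cite[Conjectures 1.11 and 1.12]{SW}.

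Theorem \ref{th:global} below strengthens their main theorem to the joint convergence of $\zeta$ and $|\zeta|^2$. Theorem \ref{th:meso} proves the corresponding statement in every shrinking window that is long compared with the mean spacing of the zeros, and shows that this range cannot be enlarged.

The link between zeta and log-correlated fields was put forward by Fyodorov, Hiary and Keating (see \cite{FK}), and their prediction for the size of the local maximum was confirmed in \cite{ABR}. For the random Euler product, the critical measure was constructed in \cite{SW} and studied further in \cite{GW,HKK}. Vihko \cite{Vi} proved the analogue of \cite[Theorem 1.1]{SW} for Dirichlet characters.

For the integral of $|\zeta|^2$ over a random window, the closest results we know are upper bounds. Harper \cite{H2} proved the bound of the conjectured order in windows of fixed length. Arguin and Hamdan \cite{AH} treated windows of length $(\log T)^{-c}$ with $0\le c<1$. Atherfold \cite{At} proved such bounds for Dirichlet characters when $c<1/3$, and conjectured the limit law for $c=0$. A proof of \cite[Conjecture 1.11]{SW}, that is, of the case of $|\zeta|^2$ in a window of fixed length, has been announced as forthcoming work of Harper, Saksman and Webb; see \cite[Section 1.1]{At}. We have not seen that work and claim no priority for this special case.

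\subsection{Definitions and the main result on the global scale}\label{ss:global}

We treat two families at once. Each consists of a random $L$-function $\LL$ and a random point $\mathbf z=(\mathbf z_p)$ of the torus $\T^\infty$ indexed by the primes.
\begin{itemize}
\item[(Z)] $\tau$ is uniform on $[0,T]$, or on $[T,2T]$. We put $\LL(s)=\zeta(s+i\tau)$ and $\mathbf z_p=p^{-i\tau}$.
\item[(D)] $T=q-1$ with $q$ prime, and $\chi$ is a uniformly chosen non-principal character modulo $q$. We put $\LL(s)=L(s,\chi)$ and $\mathbf z_p=\chi(p)$, except that $\mathbf z_q=1$.
\end{itemize}
We write $\aP,\aE$ for probability and expectation in the family. The symbols $\Prob,\E$ refer to Haar measure on $\T^\infty$, under which the coordinates $z_p$ are independent and uniform on the circle, and also to the Gaussian model below.

The Fourier transform is $\widehat g(u)=\int g(x)e^{-2\pi iux}dx$, and $\|g\|_{-\alpha}^2=\int|\widehat g(u)|^2(1+u^2)^{-\alpha}du$. The topology of $W^{-\alpha,2}_{\rm loc}(\R)$ is given by the seminorms $\|fg\|_{-\alpha}$ with $f\in C_c^\infty(\R)$. We let $\mathcal M$ be the space of Radon measures on $\R$ with the vague topology.

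Put $\zeta_y(x)=\prod_{p\le y}(1-z_pp^{-1/2-ix})^{-1}$. Under $\Prob$, the limiting objects are
\[
\zeta_{\rm rand}=\lim_{y\to\infty}\zeta_y,\qquad
\xi(dx)=\lim_{y\to\infty}\sqrt{\log\log y}\;\frac{|\zeta_y(x)|^2}{\E|\zeta_y(x)|^2}\,dx .
\]
The first limit exists almost surely in $W^{-\alpha,2}_{\rm loc}(\R)$ for $\alpha>1/2$ \cite[Section 2]{SW}. The second is the non-trivial measure of \cite[Theorem 1.9]{SW}: a critical Gaussian multiplicative chaos multiplied by a positive continuous function. That limit exists in probability \cite[Theorem 1]{HKK}, a fact which our argument reproves along the sequence of $y$ that we use.

\begin{theorem}\label{th:global}
Let $\alpha>1/2$. In both families, as $T\to\infty$,
\[
\Big(\mathbf z,\ \LL(\tfrac12+ix),\ \frac{\sqrt{\log\log T}}{\log T}\,|\LL(\tfrac12+ix)|^2dx\Big)
\overset{d}{\longrightarrow}(z,\ \zeta_{\rm rand},\ \xi)
\]
in $\T^\infty\times W^{-\alpha,2}_{\rm loc}(\R)\times\mathcal M$.
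\end{theorem}

Since $\xi$ is stationary, it almost surely gives no mass to a given point. The convergence therefore persists after restricting the measures to $[0,1]$. This gives \cite[Conjecture 1.11]{SW} and \cite[Conjecture 1]{At}, and shows that the constant left open in the former equals one.

\begin{corollary}\label{co:moments}
Let $0<s<1$. In family {\rm(D)}, and in family {\rm(Z)} with $\tau\in[T,2T]$,
\[
\aE\Big(\int_{-1/2}^{1/2}|\LL(\tfrac12+ix)|^2dx\Big)^s\sim
\E\big[\xi([0,1])^s\big]\Big(\frac{\log T}{\sqrt{\log\log T}}\Big)^s .
\]
\end{corollary}

\subsection{The mesoscopic scale}\label{ss:meso}

Let $B^\C$ be a complex Brownian motion with $\E|B^\C_u|^2=u$, and put
\[
\mathsf Y_0(x)=\int_0^1\frac{e^{-2\pi ixu}-1}{\sqrt u}\,dB^\C_u,\qquad
\mathsf Y_k(x)=\int_{e^{k-1}}^{e^k}\frac{e^{-2\pi ixu}}{\sqrt u}\,dB^\C_u\quad(k\ge1).
\]
With $\eta_k=\exp(\mathsf Y_0+\dots+\mathsf Y_k)$, define
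\[
\eta=\lim_{k\to\infty}\eta_k,\qquad
\xi_{\rm meso}(dx)=\lim_{k\to\infty}\sqrt k\,e^{-k}|\eta_k(x)|^2dx .
\]
Here $\eta$ is the complex chaos of \cite[Section 5]{SW}. It is the limit of an $L^2$-bounded martingale in $W^{-\alpha,2}_{\rm loc}(\R)$, and its restriction to $(0,1)$ is almost surely non-zero. The measure $\xi_{\rm meso}$ is the critical chaos of the same field in the Seneta--Heyde normalization (compare \cite{DRSV}). We verify in Section \ref{se:limit} that this limit exists in probability and charges every interval.

As in \cite{SW}, $W^{-\alpha,2}_{\rm mult}(0,1)$ denotes the space of non-zero elements of $W^{-\alpha,2}(0,1)$ modulo non-zero complex scalars, with the quotient topology.

\begin{theorem}\label{th:meso}
Let $\alpha>1/2$ and $\delta=\delta_T\to0^+$. In either family, put
\[
H=\delta\log T,\qquad
\Pi_T=\prod_{p\le e^{2\pi/\delta}}\Big(1-\frac{\mathbf z_p}{\sqrt p}\Big)^{-1},\qquad
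\eta^T(x)=\frac{\LL(\frac12+i\delta x)}{\Pi_T}.
\]

\noindent{\bf(i)} If $H\to\infty$, however slowly, then
\[
\Big(\frac{\log\Pi_T}{\sqrt{\log(1/\delta)}},\ \eta^T,\ 2\pi e^\gamma\,\frac{\sqrt{\log H}}{H}\,|\eta^T(x)|^2dx\Big)
\overset{d}{\longrightarrow}(Z,\ \eta,\ \xi_{\rm meso})
\]
in $\C\times W^{-\alpha,2}_{\rm loc}(\R)\times\mathcal M$. Here $\gamma$ is Euler's constant, $\log\Pi_T$ is the sum of the principal logarithms of the factors, and $Z$ is a standard complex Gaussian independent of $B^\C$.

\smallskip
\noindent{\bf(ii)} The function $\LL(\frac12+i\delta x)$ converges in law to $\eta$ in $W^{-\alpha,2}_{\rm mult}(0,1)$ if and only if $H\to\infty$.
\end{theorem}

\subsection{Outline of the proof}

We split the primes into three ranges. The small primes, up to $e^{2\pi/\delta}$, give a factor that is smooth across the window. The intermediate primes form about $\log H$ blocks, along which the logarithm of the Euler product is a random walk. The large primes are the rest. The aim is to show that, once the small primes are divided out, both $\LL$ and $|\LL|^2$ are close in probability to functionals of a bounded number of blocks.

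Section \ref{se:compare} sets up the comparison with Haar measure. Since we only need to show that certain mean squares are small, a one-sided inequality suffices. In Section \ref{se:factor} we remove the small primes with a mollifier. For this to work when $H$ grows slowly, the approximate functional equation is smoothed over a very long range. We then shorten its main sum to length slightly below $\sqrt T$. The part discarded is negligible even on the critical scale, and the fourth moment of what remains has only diagonal terms. In Section \ref{se:critical} we insert a barrier and remove the large primes, and then the blocks one at a time, by conditional variance bounds. The barrier is smoothed with the Gumbel distribution function, so that the Poincar\'e inequality on the torus can replace two-point ballot estimates. Section \ref{se:limit} completes the proofs.

Several ingredients come from earlier work. The factorization into smooth and rough parts, band-limited majorants and polynomial approximation of barriers are used by Harper \cite{H2,H3}; see also \cite{ABR,At}. Products of truncated exponentials over blocks of primes come from \cite{H1,RS}. Conditioning on an early generation to obtain the Seneta--Heyde limit follows the theory of branching random walks \cite{AS,BM}.

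\subsection{Further comments and questions}

We do not prove the subcritical conjecture \cite[Conjecture 1.10]{SW} on $|\zeta|^\beta$ for $\beta<2$. Our argument expands $|\zeta|^2$ as a quadratic form, whereas for $\beta<2$ even the normalizing constant is expected to depend on the local statistics of the zeros. Likewise, when $H$ stays bounded we only exclude the limit $\eta$; we do not identify the microscopic limit. Finally, Theorem \ref{th:meso} concerns convergence in law after division by a scalar. We make no claim about the range of validity of the unnormalized Wasserstein estimate in \cite[Theorem 1.2]{SW}.

\section{Comparison with independent phases}\label{se:compare}

In this section we fix notation and collect the tools for passing from $\Prob$ to $\aP$. Until the last proof of Section \ref{se:limit}, either $\delta=1$ or $\delta\to0$, we have $H=\delta\log T\to\infty$, and $T$ is large. We fix a compact interval $I\ni0$; test functions $f$ are real, smooth and supported in its interior. Implied constants may depend on $I$, $f$ and $\alpha$, and on other parameters only where indicated. The notation $X=O_{\aP}(c_T)$ means that $X/c_T$ is tight under $\aP$.

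Extend $p\mapsto z_p$ to a completely multiplicative function $z(m)$, and put $u_m=\delta\log m/2\pi$. For a function $F$ on $\T^\infty$, let $F(x)$ be its value at $(z_pp^{-i\delta x})_p$, and let $F'$ be the derivative in $x$. Thus $z(m)$ becomes $z(m)e^{-2\pi iu_mx}$. Under $\aP$ we take $z=\mathbf z$. The norms $\|F\|_2$ and $\|F\|_4$ always refer to Haar measure.

For integers $k$, let
\[
y_k=\exp(2\pi e^k/\delta),\qquad
Y_k=\sum_{y_{k-1}<p\le y_k}\ \sum_{j\ge1}\frac{z_p^j}{jp^{j/2}},\qquad
\Pi=\exp\sum_{k\le0}Y_k .
\]
In particular $\Pi_T=\Pi(0)$. For $k\ge0$, let
\begin{gather*}
P_k=e^{Y_1+\dots+Y_k},\qquad \mu_k=\log\|P_k\|_2^2=-\sum_{y_0<p\le y_k}\log(1-1/p),\\
V_k=\mu_k-\log|P_k|,\qquad \rho_k=e^{-\mu_k}|P_k|^2=e^{\mu_k-2V_k},
\end{gather*}
and let $\FF_k$ be generated by the $z_p$ with $y_0<p\le y_k$. The number of blocks will be
\[
n=\lfloor\log H-20\log\log H\rfloor,\qquad\text{so that}\qquad
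e^n\asymp\frac H{n^{20}},\qquad \ell:=\log y_n\asymp\frac{\log T}{n^{20}} .
\]

By Mertens' theorem, $\mu_k=k+O(\delta)$, and the sum of $1/p$ over any block is bounded. Hoeffding's inequality therefore gives an absolute $c>0$ with
\begin{equation}\label{eq:subg}
\E\exp(c|Y_k|^2)\le2 .
\end{equation}
Let $Y_k^{(J)}$ be the part of $Y_k$ with $j\le J$. Then $|Y_k-Y_k^{(J)}|\ll2^{-J/2}$ for $J\ge2$.

An integer is \emph{$y$-smooth} if all its prime factors are at most $y$, and \emph{$y$-rough} if they all exceed $y$. By the upper bound sieve, there are $O(X/\log y)$ $y$-rough integers in $(1,X]$ \cite[Chapter 3]{MV}. Hence, for $X>0$ and $h\ge1$,
\begin{equation}\label{eq:sieve}
\sum_{\substack{X<b\le Xe^h\\ b>1,\ b\ y\text{-rough}}}\frac1b\ll\frac h{\log y}.
\end{equation}
In particular, for $k\ge 0$, the $y_k$-rough $b>1$ with $u_b$ in a given unit interval satisfy $\sum1/b\ll e^{-k}$. On such an interval $\sup|\widehat g|^2\ll\int(|\widehat g|^2+|\widehat g\,'|^2)$. By Plancherel's theorem, for $g$ supported in $I$ and all $u\in\R$,
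\begin{equation}\label{eq:sample}
\sum_{b>1,\ b\ y_k\text{-rough}}\frac{|\widehat g(u_b-u)|^2}{b}\ll e^{-k}\|g\|^2_{L^2(I)} .
\end{equation}

A \emph{polynomial of length at most $X$} is a linear combination of the functions $z(a)\overline{z(b)}$ with $a,b\le X$. It is \emph{analytic} if only $b=1$ occurs.

\begin{lemma}\label{le:dom}
{\bf(i)} If $F\ge0$ is a polynomial of length at most $T$, then $\aE F(x)\ll\E F$, uniformly in $x\in\R$.

\noindent{\bf(ii)} If $F=\sum_{m\le T}c_mz(m)$ and $u\in\R$, then
\begin{align}
\aE\sup_I|F|^2&\ll\|F\|_2^2+\|F\|_2\|F'\|_2,\label{eq:sup}\\
\aE\|fe^{2\pi iux}F\|_{-\alpha}^2&\ll\sum_m|c_m|^2(1+|u_m-u|)^{-2\alpha}.\label{eq:sob}
\end{align}
With $\E$ in place of $\aE$, no restriction on the length is needed.
\end{lemma}

\begin{proof}
(i) In family (D), add the principal character and use orthogonality. In family (Z), the density of $\tau/T$ is at most a constant times $w(v)=\frac1{2\pi}\big(\frac{\sin(v/2)}{v/2}\big)^2$. For $a,b\le T$ we have
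\[
\int w(v)(b/a)^{iTv}dv=(1-T|\log(b/a)|)_+=\mathbf 1_{a=b}.
\]

(ii) For \eqref{eq:sup}, use $\sup_I|F|^2\ll\int_I(|F|^2+|FF'|)$, Cauchy--Schwarz and (i). The Fourier transform of $fe^{2\pi iux}F$ at $v$ is $\sum c_mz(m)\widehat f(v+u_m-u)$. Applying (i) to its squared modulus and integrating against $(1+v^2)^{-\alpha}$ gives \eqref{eq:sob}.
\end{proof}

\begin{lemma}\label{le:good}
The event $\GG=\{\sup_I|Y_k|\le n+|k|\text{ for all }k\le n\}$ satisfies $\aP(\GG)\to1$. Moreover,
\[
\sup_I|\log\Pi|=O_{\aP}(\sqrt{\log\log T}),\qquad \sup_I|\Pi'/\Pi|=O_{\aP}(1).
\]
\end{lemma}

\begin{proof}
The terms with $j\ge3$ contribute $O(1)$ to each quantity, so we omit them. For $k\le0$, \eqref{eq:sup} gives $\aE\sup_I|Y_k^{(2)}|^2\ll1$. The $k$th condition thus fails with probability $O((n+|k|)^{-2})$.

For $1\le k\le n$, apply \eqref{eq:sup} to $F=(Y_k^{(2)})^n$, which has length at most $y_n^{2n}\le T$. We have $\|F\|_2^2\le(Cn)^n$ by \eqref{eq:subg}, and $\|F'\|_2\ll ne^n\|F\|_2$. So the $k$th condition fails with probability at most $(C'/n)^n$. Summing over $k$ proves the first claim.

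Finally, $F=\sum_{k\le0}Y_k^{(2)}$ satisfies $\|F\|_2^2\ll\log(2/\delta)\ll\log\log T$ and $\|F'\|_2+\|F''\|_2\ll1$. Apply \eqref{eq:sup} to $F$ and $F'$.
\end{proof}

Errors in polynomial approximation will be bounded by the function
\[
\err=\exp\Big(-n^3+n^{-1/2}\sum_{k=1}^n|Y_k|^2\Big).
\]
By \eqref{eq:subg}, independence and the definition of $\GG$,
\begin{equation}\label{eq:err}
\|\err\|_2\le e^{-n^3/2},\qquad \E[\err\,|\,\FF_r]\le2^n\err,\qquad \sup_I\err\le e^{-n^3/2}\ \text{ on }\GG .
\end{equation}

\begin{lemma}\label{le:poly}
{\bf(i)} For $1\le k\le n$ there is an analytic polynomial $P_k^*$ of length at most $y_n^{n^8}$ with $|P_k-P_k^*|\le\err$. Its coefficients lie between $0$ and those of $P_k$.

\noindent{\bf(ii)} There is an analytic polynomial $M$ in $(z_p)_{p\le y_0}$, of length at most $y_n$, such that $\|M\Pi-1\|_4\le1/H$, and $\sup_I|M\Pi-1|\le1/H$ on $\GG$.

\noindent{\bf(iii)} Let $\psi_1,\dots,\psi_n$ be bounded analytic functions on the strip $|\Im v|<1$ with $\prod_k\sup|\psi_k|\le e^{2n}$. Then $\prod_k\psi_k(V_k)$ is within $\err$ of an $\FF_n$-measurable polynomial of length at most $y_n^{n^{16}}$.
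\end{lemma}

\begin{proof}
Let $\exp_J$ be the Taylor polynomial of $\exp$ of degree $J$. If $|w-w^*|\le1$, then
\begin{equation}\label{eq:taylor}
|e^w-\exp_J(w^*)|\ll(|w-w^*|+2^{-J})e^{2|w|}.
\end{equation}

(i) Take $J=n^4$ and $P_k^*=\exp_J(Y_1^{(J)}+\dots+Y_k^{(J)})$. The error bound follows from \eqref{eq:taylor} and $2\sum_{j=1}^n|Y_j|\le n^{3/2}+n^{-1/2}\sum_{j=1}^n|Y_j|^2$. The claim about coefficients holds because we have only deleted terms from a series with non-negative coefficients.

(ii) Take $J_k=(n+|k|)^2$, $M_k=\exp_{J_k}(-Y_k^{(J_k)})$ and $M=\prod_{k\le0}M_k$. The logarithm of the length is at most $\sum_{k\le0}J_k^2\log y_k\ll n^4/\delta=o(\ell)$. By \eqref{eq:taylor},
\[
|M_ke^{Y_k}-1|\ll2^{-J_k/2}e^{3|Y_k|}.
\]
Multiplying over $k$ gives the bound on $\GG$, since $H\le e^{2n}$. The $L^4$ bound follows in the same way from \eqref{eq:subg} and the independence of the factors.

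(iii) We may assume $|\psi_k|\le1$ and aim for an error $e^{-2n}\err$. Each $\psi_k$ is then $1$-Lipschitz on $\R$. So replacing $V_k$ by $V_k^*=\mu_k-\Re\sum_{j=1}^kY_j^{(n^4)}$ changes the product by $O(n^22^{-n^4/2})$.

Bernstein's theorem \cite[Theorem 8.2]{Tr} says that a function analytic and bounded by $1$ in the Bernstein ellipse with parameter $\varrho$ is within $2\varrho^{-d}/(\varrho-1)$ of a polynomial of degree $d$ on $[-1,1]$. Apply it to $\psi_k(n^7\,\cdot)$ with $\varrho=1+n^{-7}$ and $d=n^{11}$. We obtain polynomials $Q_k$ with $|\psi_k-Q_k|\le e^{-n^4/2}$ on $[-n^7,n^7]$. Outside this interval, the extremal property of Chebyshev polynomials gives $|Q_k(v)|\le2(2|v|/n^7)^{d}$.

The polynomial $\prod_kQ_k(V_k^*)$ has the required length, and it has the required accuracy when $\max_k|V_k^*|\le n^7$. Suppose instead that $\max_k|V_k^*|=\lambda n^7$ with $\lambda>1$. The error is then at most $(4\lambda)^{n^{12}}$. On the other hand $\sum_{k=1}^n|Y_k|\ge\lambda n^7/2$, so $\err\ge\exp(\lambda^2n^{25/2}/4-n^3)$. This exceeds $e^{2n}(4\lambda)^{n^{12}}$ for large $n$.
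\end{proof}

We last record the limit law of a bounded number of blocks.

\begin{lemma}\label{le:finite}
We have $\mathbf z\overset d\to z$ in $\T^\infty$. If $\delta\to0$ and $r$ is fixed, then under both $\aP$ and $\Prob$,
\[
\Big(\frac{\log\Pi(0)}{\sqrt{\log(1/\delta)}},\ \log\Pi-\log\Pi(0),\ Y_1,\dots,Y_r\Big)
\overset d\longrightarrow(Z,\mathsf Y_0,\mathsf Y_1,\dots,\mathsf Y_r)
\]
in $\C\times C^1(I)^{r+1}$, with $Z$ independent of the other coordinates.
\end{lemma}

\begin{proof}
In both families, for $a,b\le T$,
\begin{equation}\label{eq:orth}
\aE\,z(a)\overline{z(b)}=\mathbf 1_{a=b}+O(\max(a,b)/T).
\end{equation}
This proves the first claim.

For the second, the terms with $j\ge3$ contribute $o(1)$ to every coordinate. By Lemma \ref{le:dom}(i), the terms with $j=2$ contribute $o(1)$ in mean square, where functions are measured in $W^{2,2}(I)$. The terms with $j=1$ are bounded in the same sense. This gives tightness in $C^1(I)$, and it remains to find the finite-dimensional limits of the terms with $j=1$.

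Since $y_r=T^{o(1)}$, \eqref{eq:orth} shows that their mixed moments of any fixed order under $\aP$ and under $\Prob$ differ by $o(1)$. Under $\Prob$ they are sums of independent, rotation invariant, uniformly small variables. By Mertens' theorem, $\sum_pp^{-1}g(u_p)\to\int_0^\infty g(u)\,du/u$ whenever $g$ is piecewise continuous, has bounded support and is $O(u)$. So the last $r+1$ coordinates have the right limiting covariances. The first has variance tending to $1$, and covariance $O(1/\sqrt{\log(1/\delta)})$ with the others. The central limit theorem and Hoeffding's inequality give convergence of all moments to the Gaussian ones.
\end{proof}

\section{Removing the small primes: the complex chaos}\label{se:factor}

We now approximate
\[
\ZZ(x)=\LL(\tfrac12+i\delta x)/\Pi(x)
\]
by polynomials. The functional equation can be written as
\begin{equation}\label{eq:fe}
\LL(\tfrac12+it)=\omega_0(t)\,T^{-it}\,\overline{\LL(\tfrac12+it)},\qquad|\omega_0(t)|=1 .
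\end{equation}
By Stirling's formula,
\begin{equation}\label{eq:omega}
\sup_{t\in\R}\frac{|\omega_0'(t)|}{\log(2+|t|)}=O_{\aP}(1),
\end{equation}
and each higher derivative of $\omega_0$ is $O_{\aP}(1)$ on compact sets. In family (Z), for example, $|\omega_0'(t)|=|\log((2+|\tau+t|)/T)|+O(1)$.

Fix a smooth non-increasing function $\phi$ with $\phi=1$ on $(-\infty,-1]$ and $\phi(u)+\phi(-u)=1$. Define
\[
D=\sum_m\frac{z(m)}{\sqrt m}\,\phi\Big(\frac{\log(m/\sqrt T)}{\ell}\Big).
\]
The function $\Phi(w)=-\int\phi'(u)e^{wu}du$ is entire, real on the imaginary axis, and rapidly decreasing in vertical strips. It satisfies $\Phi(0)=1$ and
\begin{equation}\label{eq:mellin}
\phi(u)=\frac1{2\pi i}\int_{\Re w=c}e^{-wu}\Phi(w)\frac{dw}w\qquad(c>0).
\end{equation}
The following approximate functional equation is proved in Appendix \ref{app:afe}.

\begin{lemma}\label{le:afe}
In $L^2(I)$,
\[
\LL(\tfrac12+i\delta x)=D(x)+\omega_0(\delta x)e^{-iHx}\overline{D(x)}+O_{\aP}\big((\log T)^{-1/3}\big).
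\]
\end{lemma}

From now on, $a$ denotes a $y_n$-smooth integer, and $b,b'$ denote $y_n$-rough integers. Put
\[
N=T^{1/2-1/n},\qquad R=\sum_{b\le N}\frac{z(b)}{\sqrt b},\qquad
\Lambda=\|R\|_2^2,\qquad \kappa=2e^{\mu_n}\Lambda .
\]
By \eqref{eq:sieve} and the bound $\sum_{p\le y_n}\log p/(p-1)\ll\ell$,
\[
\sum_{m\le N}\frac1m=\sum_a\frac1a\Big(\Lambda+O\Big(1+\frac{\log a}\ell\Big)\Big)
=(\Lambda+O(1))\prod_{p\le y_n}\Big(1-\frac1p\Big)^{-1}.
\]
It follows that
\begin{equation}\label{eq:kappa}
\Lambda\asymp n^{20},\qquad \kappa\sim\log T\prod_{p\le y_0}\Big(1-\frac1p\Big)\asymp H .
\end{equation}

\begin{proposition}\label{pr:factor}
We have $\|MD-P_n^*R\|_2^2\ll H/n$ and $\|MD\|_2^2\ll H$. Moreover, there is a random unimodular function $\omega$ with $\|\omega\|_{C^1(I)}=O_{\aP}(1)$ such that
\[
\|\ZZ-MD-\omega e^{-iHx}\overline{MD}\|_{L^2(I)}\to0\qquad\text{in $\aP$-probability.}
\]
\end{proposition}

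\begin{proof}
Let $\Pi_s$ and $P_{n,s}$ be the products $\Pi$ and $P_n$ with $z_p$ replaced by $z_pp^{-s}$. Put $s_b=\log(\sqrt T/b)/\ell$. By \eqref{eq:mellin}, $D=\sum_bz(b)b^{-1/2}D_b$, where
\[
D_b=\frac1{2\pi i}\int_{\Re w=1}\Pi_{w/\ell}\,P_{n,w/\ell}\;e^{ws_b}\,\Phi(w)\frac{dw}w .
\]

Let $s=w/\ell$ with $\Re w=\pm1$. Then $\|P_{n,s}\|_2^2=\prod_{y_0<p\le y_n}(1-p^{-1\mp2/\ell})^{-1}\ll e^n$. Also, $\log(\Pi_s/\Pi)$ is a sum of independent centred terms of size $O(p^{-1/2}\min(1,|w|\log p/\ell))$. The squares of these bounds sum to $O(\log(2|w|))$, so Hoeffding's lemma gives $\|\Pi_s/\Pi\|_4\ll|w|^C$. By independence and H\"older's inequality,
\[
\|M\Pi_sP_{n,s}\|_2\le\|M\Pi\|_4\,\|\Pi_s/\Pi\|_4\,\|P_{n,s}\|_2\ll|w|^Ce^{n/2}.
\]
If $s_b\ge0$, move the contour to $\Re w=-1$, crossing only the pole at $w=0$. For either sign of $s_b$ we find
\[
\big\|MD_b-M\Pi P_n\mathbf 1_{b\le\sqrt T}\big\|_2\ll e^{n/2-|s_b|}.
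\]
The $z(b)$ are orthonormal and independent of $(z_p)_{p\le y_n}$. Hence, by \eqref{eq:sieve},
\[
\|MD-M\Pi P_nR\|_2^2\ll e^n\sum_b\frac{e^{-2|s_b|}}b+e^n\sum_{N<b\le\sqrt T}\frac1b
\ll e^n\Big(1+\frac{\log T}{n\ell}\Big)\ll\frac Hn .
\]
Since $\|P_nR\|_2^2=\kappa/2\ll H$, Lemma \ref{le:poly} and independence give
\begin{equation}\label{eq:replace}
\|M\Pi P_nR-P_nR\|_2+\|P_nR-P_n^*R\|_2=o(1).
\end{equation}
This proves the two norm bounds.

Now divide the formula of Lemma \ref{le:afe} by $\Pi$, and put $\omega=\omega_0(\delta x)\overline\Pi/\Pi$. By Lemma \ref{le:good} and \eqref{eq:omega}, the error still tends to zero and $\|\omega\|_{C^1(I)}=O_{\aP}(1)$. On $\GG$ we have $D/\Pi=MD\,(1+O(1/H))$. The length of $MD$ is at most $\sqrt T\,y_n^2\le T^{3/4}$, so Lemma \ref{le:dom} gives $\|MD\|_{L^2(I)}=O_{\aP}(\sqrt H)$. The last claim follows.
\end{proof}

\begin{proposition}\label{pr:complex}
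For $1/2<\alpha\le1$ and $\eps>0$,
\[
\lim_{r\to\infty}\limsup_{T\to\infty}\aP\big(\|f(\ZZ-P_r)\|_{-\alpha}>\eps\big)=0 .
\]
\end{proposition}

\begin{proof}
The frequencies of $MD$ satisfy $2\pi u_m\le3H/4$. So \eqref{eq:sob} gives $\aE\|fe^{iHx}MD\|_{-\alpha}^2\ll H^{1-2\alpha}$. Since $C^1$ functions are multipliers on $W^{-\alpha,2}$, the conjugate term in Proposition \ref{pr:factor} is negligible. Also $P_r-P_r^*\to0$ uniformly on $I$ on the event $\GG$. It remains to apply \eqref{eq:sob} to $MD-P_r^*$ with $u=0$.

The terms $m>T^{1/4}$ have $u_m\gg H$ and contribute $O(H^{1-2\alpha})$. For $m\le T^{1/4}$, both $D$ and $\Pi P_nR$ have coefficient $m^{-1/2}$. Hence $MD$ and $M\Pi P_nR$ have the same coefficients in this range. By \eqref{eq:replace} and \eqref{eq:err}, the coefficients of $MD-P_r^*$ in this range differ from those of $P_nR-P_r$ by $o(1)$ in $\ell^2$. The latter are at most $m^{-1/2}$ and are supported on $y_0$-rough $m>y_r$. By \eqref{eq:sieve},
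\[
\aE\|f(MD-P_r^*)\|_{-\alpha}^2\ll o(1)+\sum_{j\ge e^r-1}j^{-2\alpha},
\]
and the sum tends to zero as $r\to\infty$.
\end{proof}

\section{The critical measure}\label{se:critical}

Fix a non-zero test function $f\ge0$. The goal of this section is to approximate both
\[
\nu_T(f)=\frac{\sqrt n}\kappa\int f|\ZZ|^2dx\qquad\text{and}\qquad\xi_n(f)=\sqrt n\int f\rho_n\,dx
\]
by the same functional of $Y_1,\dots,Y_r$. In Lemmas \ref{le:ballot} and \ref{le:haar}, and in \eqref{eq:haarapprox}, the integer $n$ and $\delta\in(0,1]$ are free parameters and $T$ plays no role.

Let $\Q$ be the product measure under which $z_p$ has the Poisson density $(1-1/p)|1-z_p/\sqrt p|^{-2}$. Then $d\Q/d\Prob=\rho_k$ on $\FF_k$. By the Poisson formula, $\E_\Q\log|1-z_p/\sqrt p|=\log(1-1/p)$. So under $\Q$, the walk $(V_k)$ has independent centred increments.

Put $\theta=1/10$ and $\psi(v)=\exp(-e^{-v})$. For a sequence with $|d_k|\le k^\theta$ and for $0\le r\le n$, define
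\[
h_{r,n}(v)=\sqrt n\;\E_\Q\prod_{r<k\le n}\psi(v+V_k-V_r-d_k).
\]
We prove the following ballot estimate in Appendix \ref{app:ballot}.

\begin{lemma}\label{le:ballot}
With absolute implied constants, $h_{r,n}(v)\ll1+r+v_+$. If $r\le n^\theta$ and $v\le n^\theta$, then
\[
h_{r,n}(v)=\frac2{\sqrt\pi}\,v_++O\big((1+r)^\theta+v_+^{2\theta}\big).
\]
\end{lemma}

Let $A\ge1$ and $1\le r<n$. We use a weak barrier $d_k^-=-k^\theta$, and a strong barrier given by $d_k^+=-k^\theta$ for $k\le r$ and $d_k^+=k^\theta$ for $k>r$. Write $h^\pm$ for the corresponding functions, and set
\[
G_k^\pm=\prod_{j=1}^k\psi(V_j+A-d_j^\pm),\qquad
S^\pm=\sqrt n\int f\rho_nG_n^\pm\,dx .
\]
Then $0\le G_k^+\le G_k^-\le1$ and $G_r^+=G_r^-$. Moreover,
\begin{equation}\label{eq:Sk}
S_k:=\E[S^+|\FF_k]=\int f\rho_kG_k^+\,h_{k,n}^+(V_k+A)\,dx .
\end{equation}
Our approximating functional and its error are
\[
\Xi_{A,r}=\frac2{\sqrt\pi}\int f\rho_rG_r^-\,(V_r+A)_+dx,\qquad
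\Delta_{A,r}=\int f\rho_rG_r^-\big(r^\theta+|V_r+A|^{2\theta}\big)dx .
\]
Indeed, Lemma \ref{le:ballot} shows that at every point of $\T^\infty$,
\begin{equation}\label{eq:SXi}
|S_r-\Xi_{A,r}|\ll\Delta_{A,r}\qquad\text{if } \max(r,\,A+\sup\nolimits_IV_r)\le n^\theta .
\end{equation}

\begin{lemma}\label{le:haar}
We have $\E S^-\ll A$. For $n\ge n_0(A,r)$, uniformly in $\delta$,
\[
\E\Delta_{A,r}+\E(S^--S^+)+\E|S^+-S_r|^2\ll_Ar^{-\theta}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $\E S^-=h^-_{0,n}(A)\int f$. Since $\E_\Q G_r^-=r^{-1/2}h^-_{0,r}(A)$ and $\E_\Q V_r^2\ll r$, Cauchy--Schwarz under $\Q$ gives $\E\Delta_{A,r}\ll_Ar^{\theta-1/4}\le r^{-\theta}$. The main term in Lemma \ref{le:ballot} does not depend on the barrier. Therefore
\begin{align*}
\E(S^--S^+)&=\E_\Q\big[G_r^-\,(h_{r,n}^--h_{r,n}^+)(V_r+A)\big]\int f\\
&\ll\E\Delta_{A,r}+\E_\Q\big[r+V_r+A;\ V_r+A>n^\theta\big].
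\end{align*}
The last term tends to zero as $n\to\infty$, uniformly in $\delta$.

It remains to bound the martingale increments $S_k-S_{k-1}$ for $r<k\le n$. By \eqref{eq:Sk},
\[
S_k=\int fG_{k-1}^+\,\varphi(V_k)\,dx,\qquad
\varphi(v)=e^{\mu_k-2v}\,\widetilde h(v+A),\qquad
\widetilde h(v)=\psi(v-k^\theta)\,h^+_{k,n}(v).
\]
The function $\widetilde h$ is a positive mixture of the functions $\exp(-ce^{-v})$ with $c>0$. As $te^{-t}\le e^{-t/2}$, we have $0\le\widetilde h'(v)\le\widetilde h(v+\log2)$. Lemma \ref{le:ballot} then gives
\[
|\varphi'(v)|\ll_Ae^{\mu_k-2v}\,\psi(v+A+\log2-k^\theta)\,(k+|v|).
\]
Since $\psi$ decays doubly exponentially at $-\infty$, it follows that
\begin{equation}\label{eq:phi}
\E\,\varphi'(V_k)^2=\E_\Q\big[\varphi'(V_k)^2/\rho_k\big]
\le\sup_ve^{2v-\mu_k}\varphi'(v)^2\ll_Ak^2e^{k-2k^\theta}.
\end{equation}

Let $\partial_p$ be the derivative with respect to $\arg z_p$. For $y_{k-1}<p\le y_k$,
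\[
\partial_pV_k(x)=p^{-1/2}\Im(z_pe^{-2\pi iu_px})+O(1/p).
\]
With the real function $g=fG_{k-1}^+\varphi'(V_k)$, this gives
\[
|\partial_pS_k|\le p^{-1/2}|\widehat g(u_p)|+O(p^{-1}\|g\|_{L^2(I)}).
\]
Now apply the Poincar\'e inequality on the torus, $\operatorname{Var}F\le\sum_p\E|\partial_pF|^2$, to the variables of the $k$th block. By \eqref{eq:sample} and \eqref{eq:phi},
\[
\E|S_k-S_{k-1}|^2\le\sum_{y_{k-1}<p\le y_k}\E|\partial_pS_k|^2
\ll e^{-k}\,\E\|g\|_{L^2(I)}^2\ll_Ak^2e^{-2k^\theta}.
\]
The increments are orthogonal and $S_n=S^+$, so summing over $k>r$ finishes the proof.
\end{proof}

We return to the value of $n$ fixed in Section \ref{se:compare}. The next lemma shows that the large primes average out under the strong barrier.

\begin{lemma}\label{le:rough}
Let $\widetilde S=\sqrt n\,\Lambda^{-1}\int f\rho_nG_n^+|R|^2dx$. For fixed $A$ and $r$, we have $\E|\widetilde S-S^+|^2\to0$. Also $\|R\|_4\le\Lambda$.
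\end{lemma}

\begin{proof}
Extracting greatest common divisors, we write
\[
\frac{|R|^2}\Lambda=\sum_{\substack{b,b'\le N\\(b,b')=1}}c_{b,b'}\,z(b)\overline{z(b')},\qquad
c_{1,1}=1,\qquad0\le c_{b,b'}\le\frac1{\sqrt{bb'}} .
\]
The characters in this sum are orthonormal, which gives $\|R\|_4\le\Lambda$. They are also independent of $\FF_n$. With $g=\sqrt nf\rho_nG_n^+$, symmetry and \eqref{eq:sample} give
\[
\E\big[|\widetilde S-S^+|^2\,\big|\,\FF_n\big]
\le2\sum_{b'\le N}\frac1{b'}\sum_{b>1}\frac{|\widehat g(u_b-u_{b'})|^2}b
\ll\Lambda e^{-n}\|g\|_{L^2(I)}^2 .
\]
We have $\rho_nG_n^+\le e^{\mu_n-2V_n}\psi(V_n+A-n^\theta)\ll_Ae^{n-2n^\theta}$, and $\E\rho_n=1$. So the expectation of the right side is $O_A(n^{21}e^{-2n^\theta})$.
\end{proof}

\begin{proposition}\label{pr:critical}
For every $\eps>0$,
\begin{align}
\lim_{A\to\infty}\limsup_{r\to\infty}\limsup_{n\to\infty}\sup_{0<\delta\le1}
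\Prob\big(\big|\xi_n(f)^{1/2}-\Xi_{A,r}^{1/2}\big|>\eps\big)&=0,\label{eq:haarapprox}\\
\lim_{A\to\infty}\limsup_{r\to\infty}\limsup_{T\to\infty}
\aP\big(\big|\nu_T(f)^{1/2}-\Xi_{A,r}^{1/2}\big|>\eps\big)&=0.\label{eq:arithapprox}
\end{align}
\end{proposition}

\begin{proof}
We use the inequality $|\sqrt s-\sqrt t|^2\le|s-t|$ without further mention.

\smallskip\noindent\emph{Step 1: the weak barrier is harmless.}
Let $\BB_A$ be the event that $V_k(x)\ge-(k^\theta+A)/2$ for all $1\le k\le n$ and $x\in I$. We have $\|P_k\|_2^2\asymp e^k$. Summing over the integers $m$ composed of primes in $(y_0,y_k]$, we also have
\[
\|P_k'\|_2^2=\sum_m\frac{(\delta\log m)^2}m\ll e^{2k}\sum_mm^{-1+1/\log y_k}\ll e^{3k}.
\]
By Lemma \ref{le:poly}(i), the same upper bounds hold for $P_k^*$. Now $e^{-2V_k}\asymp e^{-2k}|P_k|^2$, and $|P_k|\le|P_k^*|+1$ on $\GG$. So \eqref{eq:sup} gives $\E\sup_Ie^{-2V_k}\ll1$ and $\aE[\mathbf 1_\GG\sup_Ie^{-2V_k}]\ll1$. By Markov's inequality,
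\begin{equation}\label{eq:BA}
\Prob(\BB_A^c)+\aP(\GG\setminus\BB_A)\ll\sum_{k\ge1}e^{-k^\theta-A}\ll e^{-A}.
\end{equation}

On $\BB_A$ we have $G_n^-\ge\exp(-Ce^{-A/2})$ throughout $I$. Hence, on this event,
\begin{equation}\label{eq:U}
0\le\sqrt{\rho_n}-\sqrt{\rho_nG_n^+}\le U:=(1+C'e^{-A/2})\sqrt{\rho_nG_n^-}-\sqrt{\rho_nG_n^+}.
\end{equation}
By Lemma \ref{le:haar}, for large $n$,
\begin{equation}\label{eq:Usmall}
\sqrt n\,\|U\|_2^2\ll e^{-A}\,\E S^-+\E(S^--S^+)\ll Ae^{-A}+O_A(r^{-\theta}).
\end{equation}

On $\BB_A$, the triangle inequality gives $|\xi_n(f)^{1/2}-(S^+)^{1/2}|^2\le\sqrt n\int fU^2$. Also, by \eqref{eq:sup}, $\sup_IV_r$ is tight under $\Prob$, uniformly in $\delta$. Thus \eqref{eq:BA}, \eqref{eq:Usmall}, Lemma \ref{le:haar} and \eqref{eq:SXi} prove \eqref{eq:haarapprox}.

\smallskip\noindent\emph{Step 2: the cross term in the functional equation.}
Introduce the random seminorm
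\[
\langle g\rangle=\Big(\frac{\sqrt n}\Lambda\int f\,|gR|^2dx\Big)^{1/2},
\]
and put $F=P_n^*R$. By Proposition \ref{pr:factor} and Lemma \ref{le:dom}, in $L^2(I)$,
\[
\ZZ=F+\omega e^{-iHx}\overline F+O_{\aP}(\sqrt{H/n}).
\]
As $\kappa\asymp H$, it follows that
\[
\nu_T(f)^{1/2}=\Big(\frac{2\sqrt n}\kappa\int f|F|^2
+\frac{2\sqrt n}\kappa\Re\int f\overline\omega\,e^{iHx}F^2\Big)^{1/2}+O_{\aP}(n^{-1/4}).
\]

The length of $F$ is at most $Ny_n^{n^8}\le T^{1/2-1/(2n)}$. So $e^{iHx}F^2$ is a combination of exponentials $e^{ivx}$ with $v\ge\lambda:=H/n$. Take a Schwartz function $K$ with integral $1$ and with $\widehat K$ supported in $(-\frac1{2\pi},\frac1{2\pi})$. Put $K_\lambda(x)=\lambda K(\lambda x)$ and $g=f\overline\omega$. Then
\[
\int(g*K_\lambda)\,e^{iHx}F^2dx=0,\qquad
|g-g*K_\lambda|(x)\ll\frac{\|g\|_{C^1}}{\lambda(1+x^2)} .
\]
By Lemma \ref{le:dom}, $\aE\int_\R|F|^2(1+x^2)^{-1}dx\ll H$. Hence $\int ge^{iHx}F^2=O_{\aP}(n)$, which is negligible. Replacing $P_n^*$ by $P_n$ on $\GG$ and recalling that $\kappa=2e^{\mu_n}\Lambda$, we obtain
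\begin{equation}\label{eq:step2}
\nu_T(f)^{1/2}-\langle\sqrt{\rho_n}\rangle\to0\qquad\text{in $\aP$-probability.}
\end{equation}

\smallskip\noindent\emph{Step 3: inserting the strong barrier.}
In the strip $|\Im v|<1$ we have $|\psi(v)|\le\exp(-e^{-\Re v}/2)$. Also $\sqrt{\psi(v)}=\psi(v+\log2)$ on $\R$. So for fixed $A$ and large $n$, Lemma \ref{le:poly}(iii) applies to $\rho_nG_n^+$ and to $(\rho_nG_n^\pm)^{1/2}$. Indeed, after the power of $\rho_n$ is absorbed into the last factor, that factor is $O(e^{n+2A+2n^\theta})$ and the others are bounded by $1$.

In particular, $U$ is within $O(\err)$ of an $\FF_n$-measurable polynomial $U^*$, and $|U^*R|^2$ has length at most $Ny_n^{2n^{16}}\le T$. By Lemma \ref{le:dom} and \eqref{eq:err},
\[
\aE\big[\mathbf 1_\GG\langle U\rangle^2\big]\ll\aE\langle U^*\rangle^2+o(1)\ll\sqrt n\,\|U\|_2^2+o(1).
\]
Since $\widetilde S=\langle(\rho_nG_n^+)^{1/2}\rangle^2$, \eqref{eq:U} and \eqref{eq:Usmall} give
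\begin{equation}\label{eq:step3}
\aE\Big[\mathbf 1_{\GG\cap\BB_A}\big|\langle\sqrt{\rho_n}\rangle-\widetilde S^{1/2}\big|^2\Big]
\ll Ae^{-A}+O_A(r^{-\theta})+o(1).
\end{equation}

\smallskip\noindent\emph{Step 4: removing all but $r$ blocks.}
With $\Psi=\rho_nG_n^+$, we have the identity
\[
X:=\widetilde S-S_r=\sqrt n\int f\Big(\Psi\frac{|R|^2}\Lambda-\E[\Psi|\FF_r]\Big)dx
\]
between continuous functions on $\T^\infty$. Let $X^*$ be the result of replacing $\Psi$ by its polynomial approximation. Conditional expectation only deletes terms from a polynomial. So $X^*$ is a polynomial of length at most
\[
Ny_n^{n^{16}}=T^{1/2-1/n+O(n^{-4})}\le\sqrt T,
\]
and Lemma \ref{le:dom} applies to $|X^*|^2$.

By \eqref{eq:err}, the independence of $R$ and $\err$, and $\|R\|_4\le\Lambda$, we have $\|X-X^*\|_2\to0$. By \eqref{eq:err} and $\aE|R(x)|^2\ll\Lambda$, we have $\aE[\mathbf 1_\GG|X-X^*|]\to0$. Lemmas \ref{le:haar} and \ref{le:rough} now give
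\begin{equation}\label{eq:step4}
\aE|X^*|^2\ll\E|\widetilde S-S^+|^2+\E|S^+-S_r|^2+o(1)\ll_Ar^{-\theta}+o(1).
\end{equation}

Finally, by Lemma \ref{le:finite}, the pair $(\sup_IV_r,\Delta_{A,r})$ has the same limit law under $\aP$ as under $\Prob$. So the condition in \eqref{eq:SXi} holds with $\aP$-probability tending to one, and
\[
\limsup_{T\to\infty}\aP(\Delta_{A,r}\ge\eps)\ll_Ar^{-\theta}/\eps .
\]
Together with \eqref{eq:SXi}, \eqref{eq:BA} and \eqref{eq:step2}--\eqref{eq:step4}, this proves \eqref{eq:arithapprox}.
\end{proof}

\section{Passing to the limit: proof of Theorems \ref{th:global} and \ref{th:meso}}\label{se:limit}

\begin{proof}[Proof of Theorem \ref{th:global} and Theorem \ref{th:meso}{\rm(i)}]
We may assume that $\alpha\le1$. If $\delta=1$, let the \emph{limit model} be Haar measure. If $\delta\to0$, let it be the Gaussian model in which $Y_k=\mathsf Y_k$ and $\mu_k=k$ for $k\ge1$. By Lemma \ref{le:finite} and the portmanteau theorem, \eqref{eq:haarapprox} holds in the limit model.

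Consequently $\xi_n(f)^{1/2}$ is Cauchy in probability there, for every $I$ and every test function $f\ge0$. Using a countable dense family of test functions, we obtain a random Radon measure $\xi_\infty$ such that $\sqrt n\rho_n\,dx\to\xi_\infty$ vaguely in probability. Moreover $\Xi_{A,r}\to\xi_\infty(f)$ in probability as $r\to\infty$ and then $A\to\infty$. In the limit model we also have $P_r\to P_\infty$ in $W^{-\alpha,2}_{\rm loc}(\R)$, where $P_\infty=\zeta_{\rm rand}/\Pi$ or $P_\infty=e^{-\mathsf Y_0}\eta$ respectively.

Now fix finitely many test functions. For fixed $A$ and $r$, the corresponding variables $fP_r$ and $\Xi_{A,r}$ converge in law under $\aP$ to their counterparts in the limit model, jointly with the variables of Lemma \ref{le:finite}. Propositions \ref{pr:complex} and \ref{pr:critical} allow us to interchange the limits \cite[Theorem 3.2]{Bi}. Thus
\[
\Big(\ZZ,\ \frac{\sqrt n}\kappa|\ZZ|^2dx\Big)\overset d\longrightarrow(P_\infty,\xi_\infty)
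\qquad\text{in }W^{-\alpha,2}_{\rm loc}(\R)\times\mathcal M,
\]
jointly with those variables. Multiplication by a $C^1$ function is jointly continuous on $W^{-\alpha,2}_{\rm loc}(\R)$, and so is multiplication by its squared modulus on $\mathcal M$.

If $\delta=1$, multiply by $\Pi$. Here $n\sim\log\log T$, and $\kappa\sim\log T/\|\Pi\|_2^2$ by \eqref{eq:kappa}. Since $\Pi P_k=\zeta_{y_k}$ and $\log\log y_k\sim k$, we have $|\Pi|^2\xi_\infty/\|\Pi\|_2^2=\xi$. This proves Theorem \ref{th:global}.

If $\delta\to0$, multiply by $\Pi/\Pi(0)$, which converges to $e^{\mathsf Y_0}$. Here $n\sim\log H$, and $\kappa\sim e^{-\gamma}H/2\pi$ by \eqref{eq:kappa} and Mertens' formula. Since $|e^{\mathsf Y_0}|^2\xi_\infty=\xi_{\rm meso}$, this proves Theorem \ref{th:meso}(i).

Let us also check that the limit measures charge every interval. Take $r=1$ and a large fixed $A$. By Lemmas \ref{le:ballot} and \ref{le:haar}, we have $\E S^+=h^+_{0,n}(A)\int f\gg1$ and $\E(S^+)^2\ll1$ for large $n$, uniformly in $\delta$. Since $\xi_n(f)\ge S^+$, the Paley--Zygmund inequality shows that $\xi_\infty(f)>0$ with positive probability. This is a tail event for the independent blocks, so it has probability one.
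\end{proof}

\begin{proof}[Proof of Corollary \ref{co:moments}]
By \cite[Theorem 1]{H2} and \cite[Theorem 1]{At}, the left side is $O_s((\log T/\sqrt{\log\log T})^s)$ for every $s\in(0,1)$. Using this with an exponent in $(s,1)$ gives uniform integrability of the normalized $s$th powers. The claim follows from Theorem \ref{th:global} and the stationarity of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:meso}{\rm(ii)}]
If $H\to\infty$, the convergence follows from part (i), since $\eta$ is almost surely non-zero on $(0,1)$.

Conversely, suppose that the convergence holds and that $H\to h<\infty$ along a subsequence. For real $f_1,f_2\in C_c^\infty(0,1)$, the functional
\[
J(g)=\frac{\Im\Big(g(e^{ihx/2}f_1)\,\overline{g(e^{ihx/2}f_2)}\Big)}{\|g\|^2_{W^{-\alpha,2}(0,1)}}
\]
is well defined and continuous on $W^{-\alpha,2}_{\rm mult}(0,1)$. By \eqref{eq:fe}, the function
\[
v_T(x)\,e^{ihx/2}\LL(\tfrac12+i\delta x),\qquad
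v_T(x)=e^{i(H-h)x/2}\Big(\frac{\omega_0(0)}{\omega_0(\delta x)}\Big)^{1/2},
\]
is a constant multiple of a real function. Here the square root is the continuous branch equal to $1$ at $x=0$. Since $\delta\to0$, we have $v_T\to1$ in $C^\infty[0,1]$ in probability. Hence $J(\LL(\frac12+i\delta\,\cdot))\to0$ in probability, and so $J(\eta)=0$ almost surely.

Take the expectation of the numerator of $J(\eta)$. When $f_1$ and $f_2$ have disjoint supports, the $L^2$ convergence of $\eta_k$ gives
\begin{equation}\label{eq:real}
\iint f_1(x)f_2(x')\,\Im\big(e^{ih(x-x')/2}\,e^{C(x,x')}\big)\,dx\,dx'=0,
\end{equation}
where
\[
C(x,x')=\int_0^1(e^{-2\pi ixu}-1)(e^{2\pi ix'u}-1)\frac{du}u+\int_1^\infty e^{-2\pi i(x-x')u}\frac{du}u .
\]
As $x-x'\downarrow0$, we have $\Im C(x,x')\to-\int_0^\infty\frac{\sin u}u\,du=-\pi/2$, uniformly in $(0,1)$. So the imaginary part in \eqref{eq:real} is strictly negative when $x-x'$ is small and positive. Choosing non-zero $f_1,f_2\ge0$ supported accordingly gives a contradiction.
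\end{proof}

\appendix

\section{Proof of the approximate functional equation}\label{app:afe}

\begin{proof}[Proof of Lemma \ref{le:afe}]
We first note that, for all real $v$,
\begin{equation}\label{eq:second}
\aE|\LL(\tfrac12+iv)|^2\ll(1+|v|)^2\log T .
\end{equation}
In family (Z), this follows from the classical bound $\int_0^X|\zeta(\frac12+it)|^2dt\ll X\log X$ \cite[Chapter VII]{Ti}. In family (D), put $s=\frac12+iv$ and write
\[
L(s,\chi)=\sum_{m<q}\chi(m)m^{-s}+s\int_q^\infty\sum_{m\le u}\chi(m)\,\frac{du}{u^{s+1}} .
\]
The first sum has mean square $O(\log q)$. The inner sum has mean square $O(q)$, by periodicity and orthogonality. Minkowski's inequality gives \eqref{eq:second}.

Now let $t=\delta x$ with $x\in I$, and $s=\frac12+it$. By \eqref{eq:mellin},
\[
D(x)=\frac1{2\pi i}\int_{\Re w=1}\LL(s+w)\,T^{w/2}\,\Phi(\ell w)\frac{dw}w .
\]
Move the contour to the imaginary axis. In family (Z) we cross a pole at $w=\frac12-i(\tau+t)$. Its residue is $O(T^{1/4}e^{\ell/2}|w|^{-2})$, which is $O_{\aP}(1/T)$ uniformly in $x\in I$. Thus
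\[
D(x)=\frac12\LL(s)+\frac1{2\pi i}\,{\rm p.v.}\!\int_\R\LL(s+iv)\,T^{iv/2}\,\Phi(i\ell v)\frac{dv}v+O_{\aP}(1/T).
\]
Conjugate this identity, multiply by $\omega_0(t)T^{-it}$, and apply \eqref{eq:fe} at $t$ and at $t+v$. Since $\Phi(i\ell v)$ is real, adding the two identities gives
\begin{multline*}
D(x)+\omega_0(t)T^{-it}\overline{D(x)}-\LL(s)\\
=\frac1{2\pi i}\int_\R\LL(s+iv)\,T^{iv/2}\Big(1-\frac{\omega_0(t)}{\omega_0(t+v)}\Big)\Phi(i\ell v)\frac{dv}v+O_{\aP}(1/T).
\end{multline*}
By \eqref{eq:omega}, the integral is at most
\[
O_{\aP}(1)\int_\R|\LL(s+iv)|\log(2+|v|)\,|\Phi(i\ell v)|\,dv,
\]
with the first factor independent of $x$. By \eqref{eq:second} and Minkowski's inequality, this has $L^2(I)$ norm $O_{\aP}(\sqrt{\log T}/\ell)$. Since $\ell\gg\log T/(\log\log T)^{20}$ and $T^{-it}=e^{-iHx}$, the lemma follows.
\end{proof}

\section{Proof of the ballot estimate}\label{app:ballot}

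\begin{proof}[Proof of Lemma \ref{le:ballot}]
Under $\Q$, the increment $X_k=V_k-V_{k-1}$ is a sum of independent centred terms of size $O(p^{-1/2})$ and variance $\frac1{2p}+O(p^{-3/2})$. So the $X_k$ are uniformly subgaussian, with variance $\frac12+O(e^{-k})$.

The Berry--Esseen theorem for the $L^1$ Wasserstein distance \cite[Chapters 3--4]{CGS} states that a sum of independent centred variables with total variance one is within a constant times the sum of their third absolute moments of a standard Gaussian. Hence we can couple the $X_k$ with independent centred Gaussians $N_k$ of variance $1/2$ so that $\mathsf E|X_k-N_k|\ll e^{-k}$. Here $\mathsf P,\mathsf E$ refer to the enlarged space. We take the $N_k$ to be the unit increments of a Brownian motion.

Let $g_k$ be independent variables with distribution function $\psi$, independent of everything else. Put
\[
U_k=v+V_k-V_r,\qquad\sigma=\inf\{k>r:\ U_k<d_k+g_k\}.
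\]
Then $h_{r,n}(v)=\sqrt n\,\mathsf P(\sigma>n)$. By independence, for $r\le m\le n$,
\begin{equation}\label{eq:markov}
h_{r,n}(v)=\mathsf E[h_{m,n}(U_m);\ \sigma>m].
\end{equation}
Both claims are trivial for bounded $n$. Since $h_{r,n}$ is non-negative and increasing, we may also assume that $v\ge0$.

\smallskip\noindent\emph{Step 1: a crude asymptotic.}
We claim that for $\log n\le m\le n/2$ and all $u\in\R$,
\begin{equation}\label{eq:flat}
h_{m,n}(u)=\sqrt n\,\operatorname{erf}\Big(\frac{u_+}{\sqrt{n-m}}\Big)+O(n^\theta).
\end{equation}
Outside an event of probability $O(1/n)$, three things hold: $\sum_{k>m}|X_k-N_k|\le1$; $|g_k|\le n^\theta$ for all $k\le n$; and the Brownian motion oscillates by at most $n^\theta$ on each unit interval of $[0,n]$. On this event, survival from level $u$ at time $m$ up to time $n$ is sandwiched between the two events that the Brownian increment from time $m$ stays above $-u\pm4n^\theta$. By the reflection principle, these have probabilities $\operatorname{erf}((u\mp4n^\theta)_+/\sqrt{n-m})$. This proves \eqref{eq:flat}.

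\smallskip\noindent\emph{Step 2: optional stopping.}
Let $m\ge\max(2r,1)$. If $m$ is large, ignore the killing up to time $r'=\max(r,\lceil\log m\rceil)$ and apply \eqref{eq:flat} to $h_{r',m}$. Since $\mathsf E|U_{r'}|\le v+O(\sqrt{\log m})$, we get
\begin{equation}\label{eq:tail}
\mathsf P(\sigma>m)\ll\frac{v+m^\theta}{\sqrt m}.
\end{equation}
For bounded $m$ this is trivial. Summing over dyadic $m$ and using $\theta<1/4$,
\[
\mathsf E\sigma^\theta\ll(1+r)^\theta+\sum_{m=2^j}m^\theta\min\Big(1,\frac{v+m^\theta}{\sqrt m}\Big)
\ll K:=(1+r)^\theta+v^{2\theta}.
\]

By the definition of $\sigma$ and since $U_r\ge0$,
\[
|U_\sigma|\le\sigma^\theta+|X_\sigma|+|g_\sigma|+|g_{\sigma-1}|,
\]
where $g_0=0$. We have $|X_\sigma|\le\sigma^\theta+\sum_k(|X_k|-k^\theta)_+$, and the sum has bounded expectation. The same argument applies to the $g_k$. Hence $\mathsf E|U_\sigma|\ll K$. Optional stopping at $\min(\sigma,m)$ gives $\mathsf E[U_m;\sigma>m]=v+O(K)$ for every $m\ge r$.

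On $\{\sigma>m\}$ the negative part of $U_m$ is at most $\sigma^\theta+|g_m|$. Therefore
\begin{equation}\label{eq:stop}
\mathsf E[(U_m)_+;\ \sigma>m]=v+O(K)\qquad(m\ge r).
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
If $n\le4r$, then $h_{r,n}\le\sqrt n\ll1+r$. Otherwise take $m=\lfloor n/2\rfloor$ in \eqref{eq:markov}. By \eqref{eq:flat} and \eqref{eq:stop},
\[
h_{r,n}(v)\ll v+K+n^\theta\,\mathsf P(\sigma>m)\ll v+K\ll1+r+v .
\]
This is the first claim.

If $r,v\le n^\theta$, take $m=\lfloor\sqrt n\rfloor$ instead. Then \eqref{eq:flat} gives
\[
h_{m,n}(u)=\frac2{\sqrt\pi}\,u_++O\Big(\frac{u_+}{\sqrt n}+\frac{u_+^3}n+n^\theta\Big).
\]
We have $\mathsf E|U_m|^3\ll n^{3/4}$, and $n^\theta\,\mathsf P(\sigma>m)\ll n^{2\theta-1/4}\le1$ by \eqref{eq:tail}. So the error terms contribute $O(1)$ to \eqref{eq:markov}, and \eqref{eq:stop} gives the second claim.
\end{proof}

\end{document}
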